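# The typical number of critical points of random smooth functions on the high-dimensional sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Auffinger and Ben Arous computed the exponential growth rate of the *mean* number of critical points of given index of a mixed spherical spin glass. We prove that, for every mixture and every index, this is also the *typical* growth rate. The result can be localized in radial derivative, which proves a conjecture of Belius and Schmidt, and in energy, on an explicit region. We also show that the total number of critical points divided by its mean tends to 1 if and only if the mixture has no 2-spin term. Our result extends a theorem of Subag and Zeitouni from $p\ge32$ to all $p\geq 3$.

## 1. Introduction

### 1.1 Setting

Let $\nu(t)=\sum_{p\ge2}\beta_p^2t^p$ have radius of convergence greater than 1, with $\nu(1)=1$ and $\nu\ne t^2$. Put
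$$\nu'=\nu'(1),\qquad \nu''=\nu''(1),\qquad d=\nu''/\nu'>1,\qquad b=2\beta_2^2/\nu'\in[0,1).$$
On the unit sphere of $\mathbb R^N$ consider
$$h=\sum_p\beta_ph_p,\qquad h_p(x)=\sum J_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},$$
with independent standard Gaussian $J$. The Hamiltonian of [AB] is $H_N(\sqrt Nx)=\sqrt N\,h(x)$. Each point has a normalized energy and radial derivative,
$$z_x=(u_x,s_x)=\Big(\frac{h(x)}{\sqrt N},\ \frac{x\cdot\nabla h(x)}{\sqrt{N\nu''}}\Big).$$
We write $\mathrm{Crt}_{N,k}\{\cdots\}$ for the number of critical points of index $k$ satisfying the condition in braces, and set $\mathrm{Crt}_{N,k}(B)=\mathrm{Crt}_{N,k}\{u_x\in B\}$. Omitting $k$ means counting all indices.

Let $v_p=(1,p/\sqrt{\nu''})^T$ and $\Gamma_r=\sum_p\beta_p^2r^pv_pv_p^T$. The covariance of $\sqrt Nz_x$ is $\Gamma=\Gamma_1$, and $\Gamma_{22}=1+1/d$. The range $V$ of $\Gamma$ is a line for pure models and $\mathbb R^2$ otherwise. Inverses are taken on $V$.

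For $z=(u,s)\in V$ put $\|z\|^2=\langle z,\Gamma^{-1}z\rangle$ and
$$I(s)=\tfrac12\int_0^{|s|}\sqrt{(t^2-4)_+}\,dt,\qquad \Sigma(z)=\tfrac12\log d+\tfrac{s^2}4-I(s)-\tfrac12\|z\|^2 .$$
For fixed $s$, the function $\Sigma$ is maximal at the *ridge point* $z(s)=(s\Gamma_{12}/\Gamma_{22},s)$, where it equals
$$\bar\Sigma(s)=S(s)-I(s),\qquad S(s)=\tfrac12\log d-\frac{d-1}{4(d+1)}s^2 .$$

The main theorem of [AB] states, for non-pure $\nu$, fixed $k$ and open $B$, that
$$\frac1N\log\mathbb E\,\mathrm{Crt}_{N,k}(B)\to\sup_B\theta_k,\qquad \theta_k(u)=\max_{s\le-2}\{\Sigma(u,s)-kI(s)\}.\tag{1}$$
The maximum is at $s=-2$ when $u\ge-E_\infty$, where $E_\infty=(\nu''-\nu'+\nu'^2)/(\nu'\sqrt{\nu''})$. The function $\theta_k$ increases up to the energy $-E'_\infty>-E_\infty$ of $z(-2)$, and then decreases. Its maximum is $\Sigma_\nu=S(2)>0$.

### 1.2 Previous results

The means were computed in [ABC] for pure models and in [AB] for mixtures. The following was known about typical values.

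* **Pure models.** Subag [S] proved $\mathrm{Crt}_N((-\infty,u))/\mathbb E\,\mathrm{Crt}_N((-\infty,u))\to1$ in $L^2$ for $p\ge3$ and $u$ between the ground state and $-E_\infty$. Subag and Zeitouni [SZ] proved this for $u>-E_\infty$ when $p\ge32$, and expected it for all $p\ge3$. Auffinger and Gold [AG] treat saddles of fixed index below $-E_\infty$.
* **Nearly pure models.** Ben Arous, Subag and Zeitouni [BSZ] matched two moments on the exponential scale near the ground state.
* **Arbitrary mixtures.** Belius and Schmidt [BS] matched two moments on the exponential scale for local extrema with given radial derivative. This gives a lower bound on the count only with probability $e^{-o(N)}$. They conjectured convergence in probability [BS, Conjecture 1.2].

Some restriction on the energy is necessary, because the mean can be exponentially large below the ground state [AB, Corollary 4.1]. Kent-Dobias [KD] predicted further failures by the replica method.

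### 1.3 New results

Define
$$g(r)=\frac{\nu'(r)}{\nu'},\qquad T(r)=\frac{1-g^2}{1-r^2},\qquad \ell(r)=\frac{\log T}{\log d},\qquad \kappa(r)=(1-r^2)g'-rg,$$
$$c_r=\sqrt{\frac{1-r^2}{\nu'}}\sum_p\beta_p^2pr^{p-1}v_p,\qquad \Gamma_r^+=\Gamma+\Gamma_r-\frac{c_rc_r^T}{1+\kappa},$$
$$Q_r(z)=\|z\|^2-\langle z,(\Gamma_r^+)^{-1}z\rangle,\qquad \Lambda(z)=\inf_{0<r<1}\frac{\frac12\log T(r)-Q_r(z)}{\ell(r)} .$$
Let $\mu_{sc}$ be the semicircle law on $[-2,2]$, and let $s_\gamma\in[-2,2]$ be its $\gamma$-quantile. Indices always lie in $\{0,\dots,N-1\}$.

**Theorem 1.** For every mixture, the following limits hold in probability.

(a) If $k(N)/N\to\gamma\in[0,1]$, then $\frac1N\log \mathrm{Crt}_{N,k(N)}(\mathbb R)\to S(s_\gamma)$. In particular, the limit is $\Sigma_\nu$ for every fixed index.

(b) If $U$ is an open interval with $\sup_{U\cap(-\infty,-2]}\bar\Sigma>0$, then $\frac1N\log\mathrm{Crt}_{N,0}\{s_x\in U\}$ converges to this supremum.

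(c) Let $\nu$ be non-pure and $k$ fixed. Let $J_k$ be the set of $u$ such that $\theta_k(u)=\Sigma(u,s)>0$ and $\Lambda(u,s)>0$ for $s=-2$ (if $k=0$, for some $s\le-2$). Then $J_k$ contains a neighbourhood of $-E'_\infty$. For every nonempty open $B$ with $\sup_B\theta_k=\sup_{B\cap J_k}\theta_k$, formula (1) holds without the expectation:
$$\frac1N\log\mathrm{Crt}_{N,k}(B)\to\sup_B\theta_k .$$

After replacing $h$ by $-h$, part (b) proves the Belius–Schmidt conjecture. Theorem 1 follows from a local statement.

**Theorem 2.** Let $k=k(N)$ satisfy $k/N\to\gamma\in[0,1]$. Let $z=(u,s)\in V$, where either $s=s_\gamma$, or $k\equiv0$ and $s<-2$. Suppose $\Sigma(z)>0$ and $\Lambda(z)>0$. Then for every neighbourhood $O$ of $z$ and every $\delta>0$,
$$\mathbb P\big(\mathrm{Crt}_{N,k}\{z_x\in O\}\ge e^{N(\Sigma(z)-\delta)}\big)\to1 .$$

The next result goes beyond the exponential scale.

**Theorem 3.** (a) Suppose $\beta_2=0$. Let $U$ be an open interval, possibly unbounded, with $\sup_U\bar\Sigma>0$, and let $Z=\mathrm{Crt}_N\{s_x\in U\}$. Then $Z/\mathbb EZ\to1$ in $L^2$.

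(b) If $\beta_2\neq0$, then $\mathrm{Crt}_N(\mathbb R)/\mathbb E\,\mathrm{Crt}_N(\mathbb R)$ does not tend to 1 in probability.

In a pure model $s_x=\sqrt{p/(p-1)}\,u_x$. So part (a) covers every $p\ge3$ and every energy level above the ground state, and answers the question of [SZ].

Finally we give a converse. Put $\vartheta(z)=\sqrt2\beta_2\langle v_2,\Gamma^{-1}z\rangle$. We will see that $\Lambda(z)>0$ forces $|\vartheta(z)|<1+b$.

**Theorem 4.** (a) For each $\delta>0$ there is $c>0$ with the following property. For large $N$, every $k$, and every Borel $F\subset\{|\vartheta|\ge1+b+\delta\}$, with probability at least $1-e^{-cN}$,
$$\mathrm{Crt}_{N,k}\{z_x\in F\}\le e^{-cN}\,\mathbb E\,\mathrm{Crt}_{N,k}\{z_x\in F\}.$$

(b) Let $\nu=(2t^2+t^4)/3$, fix $k$, and let $-E_\infty^-$ be the largest zero of $\theta_k$. Then $\theta_k(-E_\infty)>0$ and $(-E_\infty,-E_\infty^-)\subset J_k$. However, for each $u<-E_\infty$ there is $c>0$ such that $\mathrm{Crt}_{N,k}((-\infty,u))\le e^{N(\theta_k(u)-c)}$ with probability tending to 1.

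For this mixture, therefore, the range in Theorem 1(c) is optimal for every $k$, up to endpoints. We do not claim optimality for all mixtures. We also prove no lower bound for fixed $k\ge1$ with $s<-2$.

**Method.** We weight each critical point by the reciprocal of its Hessian determinant, as in the classical occupation density of a random field. This removes the determinants from the Kac–Rice formulas and gives a second-moment bound with the sharp constant. That constant exceeds 1 when $\beta_2\ne0$. We show that the spectrum of the 2-spin matrix accounts for all of the excess. This last step adapts the small subgraph conditioning method of Robinson–Wormald and Janson [J].

## 2. Preliminaries

Constants $c,C>0$ do not depend on $N$. Put $n=N-1$. Unless stated otherwise, GOE matrices have entry variances $(1+\delta_{ij})/N$.

### 2.1 Kac–Rice formulas

Let $X_x$ be the Euclidean Hessian of $h/\sqrt{N\nu''}$ restricted to $x^\perp$. The spherical Hessian is $\sqrt{N\nu''}(X_x-s_x)$. The matrix $X_x$ is an $n\times n$ GOE, and $X_x$, $z_x$ and the spherical gradient are independent. Put $D_x=|\det(X_x-s_x)|$.

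Sums over $x$ and $y$ run over critical points, which are almost surely nondegenerate. Let $\mathbb P^x$ be the law conditioned on $x$ being critical. Let $\mathbb P_r$ be the law conditioned on $x$ and $y$ being critical, where $x\cdot y=r$. For rotation-invariant $F\ge0$, the Kac–Rice formula with weights [AW, Chapter 6] gives
$$\mathbb E\sum_x\frac{F(x,h)}{D_x}=\Omega_N\,\mathbb E^xF,\qquad \Omega_N=|S^{N-1}|\Big(\frac{Nd}{2\pi}\Big)^{n/2}=e^{\frac N2(1+\log d)+o(N)},\tag{2}$$
$$\mathbb E\sum_{x\ne y}\frac{F(x,y,h)}{D_xD_y}=\Omega_N^2\int\pi_N(r)\,\mathbb E_rF\,dr,\qquad \pi_N=\frac{|S^{N-2}|}{|S^{N-1}|}\,\frac{T^{-(N-2)/2}}{\sqrt{(1-r^2)(1-\kappa^2)}}.\tag{3}$$
We use (3) only for overlaps in $[-\epsilon,1)$ with $\epsilon$ small. Note that $|S^{N-2}|/|S^{N-1}|\sim\sqrt{N/2\pi}$.

To check $\pi_N$, let $e,e'$ be the unit tangent vectors at $x,y$ pointing towards each other. The normalized derivatives $G_x=\partial_eh(x)/\sqrt{\nu'}$ and $G_y=\partial_{e'}h(y)/\sqrt{\nu'}$ have correlation $\kappa$. In each of the $N-2$ directions orthogonal to $x$ and $y$, the two derivatives have correlation $g$.

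Using $e$ and $e'$ as first basis vectors, write
$$X_x=\begin{pmatrix}a_x&w_x^T\\ w_x&\hat X_x\end{pmatrix},$$
and likewise for $y$. Expand $h$ in the coordinates orthogonal to $x$ and $y$. The parts of degree 0, 1 and 2 are independent. Differentiating $\nu(x\cdot y)$ and applying Gaussian regression gives the following description under $\mathbb P_r$ (compare [S, BSZ]).

* **(G1)** The groups $(z_x,z_y,a_x,a_y)$, $(w_x,w_y)$ and $(\hat X_x,\hat X_y)$ are independent and centered Gaussian.
* **(G2)** $\hat X_x$ and $\hat X_y$ are GOE matrices with entrywise correlation $\rho=g'(r)/d$.
* **(G3)** Each of $w_x,w_y$ has i.i.d. entries of variance $(1-g'^2/(dT))/N$. The two vectors may be strongly correlated with each other.
* **(G4)** The covariance of $\sqrt N(z_x,z_y,a_x,a_y)$ is smooth in $r$ and does not depend on $N$. The vector $\sqrt{N/2}\,(z_x+z_y)$ has covariance $\Gamma_r^+$.
* **(G5)** As $r\to0$, the covariance of $\sqrt N(z_x,z_y)$ is $\Gamma\oplus\Gamma+O(r^2)$. The error is $O(|r|^3)$ if $\beta_2=0$. At $r=0$ we have $\mathrm{Cov}(a_x,s_x)=0$ and $N\,\mathrm{Cov}(a_x,s_y)=2b/d$.

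For the statements about $z_x,z_y$, the unconditioned covariances needed are $N\,\mathrm{Cov}(z_x,z_y)=\Gamma_r$, $\mathrm{Cov}(\sqrt Nz_x,G_y)=c_r$ and $\mathrm{Cov}(z_x,G_x)=0$.

### 2.2 Standard estimates

Let $K=N^{-1/2}\max_{j\le3}\sup_{|x|\le1}\|\nabla^jh(x)\|_{op}$. The $p$-th coupling tensor has expected injective norm at most $Cp\sqrt N$, and $\beta_p$ decays exponentially. Gaussian concentration therefore gives
$$\mathbb P(K>t)\le e^{-cNt^2}\qquad(t\ge C).\tag{4}$$
By Anderson's inequality, (4) also holds under $\mathbb P^x$ and $\mathbb P_r$.

We have $\|X_x\|+|s_x|\le CK$. If $x\ne y$ are critical with overlap $r\geq0$, Taylor's formula along the geodesic joining them gives
$$|(X_x-s_x)e|\le CK\sqrt{1-r}.\tag{5}$$

Let $\Phi(s)=\int\log|t-s|\,d\mu_{sc}(t)=s^2/4-1/2-I(s)$. For fixed $q\ge1$, under $\mathbb P$ and uniformly under $\mathbb P_r$,
$$\mathbb E\big[D_x^q;\ |s_x-s|\le\delta\big]^{1/q}\le e^{N(\Phi(s)+o_\delta(1))+o(N)}.\tag{6}$$
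To see this, bound $D_x$ by $\exp\operatorname{tr}\varphi(X_x)$, where $\varphi=\log(|\cdot-s|+\delta)$. Conditioning decreases covariance, so this trace is subgaussian with variance parameter $O(\delta^{-2})$. Its mean is $N\int\varphi\,d\mu_{sc}+o(N)$, because the first row of $X_x$ has expected norm $O(1)$ and $\hat X_x$ is a GOE matrix.

We use the following first-moment results [ABC; AB; BSZ, Theorem 5]. For a nondegenerate interval $U$,
$$\tfrac1N\log\mathbb E\,\mathrm{Crt}_N\{s_x\in U\}\to\sup_U\bar\Sigma .\tag{7}$$
For closed $F\subset V$ and $k/N\to\gamma$,
$$\limsup\tfrac1N\log\mathbb E\,\mathrm{Crt}_{N,k}\{z_x\in F\}\le\sup\{\Sigma(z):z\in F,\ \mu_{sc}((-\infty,s])=\gamma\}.\tag{8}$$
For fixed $k$, one may replace $\Sigma$ by $\Sigma-kI$ in (8). In this form the upper bounds follow from (2), (4), (6) and Hölder's inequality. The inputs are the GOE large deviation bounds: speed $N^2$ for the spectral measure, and speed $N$ with rate $kI$ for the $k$-th smallest eigenvalue [ABC, Theorem A.1].

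## 3. The two-point exponent

**Lemma 5.** For $0<r<1$ we have $1<T\le d$, $g'\le T$ and $\Gamma/(1+d)\preceq\Gamma_r^+\preceq2\Gamma$. On $[0,1)$,
$$\pi_N(r)\le C\sqrt N\,T^{-N/2}/(1-r).\tag{9}$$
As $r\to0$,
$$Q_r(z)-\tfrac12\log T=-\tfrac12(1-b^2)\Big(1-\frac{\vartheta(z)^2}{(1+b)^2}\Big)r^2+O(|r|^3).\tag{10}$$
The function $\Lambda$ is continuous, and $\Lambda(z)>0$ implies $|\vartheta(z)|<1+b$.

*Proof.* Write $g(r)=\mathbb Er^P$, where $P=p-1$ with probability $p\beta_p^2/\nu'$. Then $\mathbb EP=d$. Since $g<r$, we have $T>1$. The inequalities of Jensen and Bernoulli give $g^2\ge r^{2d}\ge1-d(1-r^2)$, so $T\le d$. Also $T\to d$ as $r\to1$. The bound $g'\le T$ is the Schwarz–Pick lemma.

It follows that $-r\le\kappa\le1-g^2-rg$. Since $\kappa(0)=b<1$, we get $1-\kappa^2\ge c(1-r)$, which gives (9).

The variable $G_+=(G_x+G_y)/\sqrt2$ has variance $1+\kappa\ge(1-r^2)(1+g')$. Its projection on the span of the variables $h_p(x)+h_p(y)$ has variance
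$$\frac{1-r^2}{\nu'}\sum_p\frac{\beta_p^2p^2r^{2p-2}}{1+r^p}\le(1-r^2)g',$$
because $pr^p/(1+r^p)\le p-1$. So conditioning on $G_+$ retains at least a fraction $1/(1+g')\geq 1/(1+d)$ of the variance of any element of that span. Together with $0\preceq\Gamma_r\preceq\Gamma$, this gives the bounds on $\Gamma_r^+$.

Near $r=0$,
$$\Gamma_r^+=\Gamma+r^2\beta_2^2\tfrac{1-b}{1+b}v_2v_2^T+O(|r|^3),\qquad \log T=(1-b^2)r^2+O(|r|^3).$$
This gives (10), and hence the last assertion. It also shows that the quadratic forms $Q_r/\ell(r)$ are uniformly bounded on $(0,1)$. Thus $\Lambda$ is continuous. ∎

The next lemma is a quantitative form of the main inequality of [BS]. We give a short proof. Its final convexity step is also used there.

**Lemma 6.** For $0<r<1$,
$$\frac1{\Gamma_{22}}-\frac1{(\Gamma_r^+)_{22}}\le\frac{d-1}{4(d+1)}\,\ell(r).\tag{11}$$
Consequently $\Lambda(z(s))\ge S(s)$ for all $s$.

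*Proof.* Put $q=g/r\le1$. Chebyshev's association inequality gives $g'=\mathbb E[Pr^{P-1}]\le dq$. From the definitions,
$$d\,(\Gamma_r^+)_{22}=1+d+\frac{(g+rg')(r-g)}{1+\kappa}=1+d+\frac{(q+g')(T-1)}{T+q+(1+q)g'}.$$
The second equality uses $T-1=r^2(1-q^2)/(1-r^2)$ and $(1-rg)/(1-r^2)=(T+q)/(1+q)$. So the left side of (11) equals
$$\frac d{1+d}\cdot\frac{(q+g')(T-1)}M,\qquad M=(1+q)(T+dg')+(T+q)(d+g').$$

We claim that $M\ge4\sqrt{dT}\,(q+g')$ for all numbers with $1\le T\le d$, $0\le g'\le T$ and $g'/d\le q\le1$. The claim is affine in $q$, so it suffices to check the endpoints.

* At $q=g'/d$ it reads $(d+g')(T+g')\ge4g'\sqrt{dT}$, which follows from AM–GM.
* At $q=1$ it is affine in $g'$. For $g'=0$ it reads $2T+(T+1)d\ge4\sqrt{dT}$, which follows from AM–GM. For $g'=T$ it reads
$$2T(1+d)+(1+T)(d+T)\ge4\sqrt{dT}(1+T).$$
Each term on the left is at least half of the right side. For the first term, use $(1+d)/\sqrt d\ge(1+T)/\sqrt T$.

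Thus the left side of (11) is at most $\frac{\sqrt d}{4(1+d)}\cdot\frac{T-1}{\sqrt T}$. By convexity of $\sinh$ on $[0,\infty)$,
$$\frac{T-1}{\sqrt T}=2\sinh\big(\tfrac12\log T\big)\le\ell\,\frac{d-1}{\sqrt d}.$$
This proves (11).

Finally, $\|z(s)\|^2=s^2/\Gamma_{22}$, and Cauchy–Schwarz gives $\langle z,(\Gamma_r^+)^{-1}z\rangle\ge s^2/(\Gamma_r^+)_{22}$. Hence $\frac12\log T-Q_r(z(s))\ge S(s)\ell(r)$. ∎

**Proof of Theorem 1 from Theorem 2.** The upper bounds follow from (1), (8) and Markov's inequality. For the lower bounds in (a) and (b), apply Theorem 2 at ridge points with $\bar\Sigma>0$. At these points $\Lambda\ge S\ge\bar\Sigma>0$ by Lemma 6. For (c), apply Theorem 2 at the points defining $B\cap J_k$. The set $J_k$ contains a neighbourhood of $-E'_\infty$, because $\Sigma$ and $\Lambda$ are continuous and positive at $z(-2)$, and $-E'_\infty>-E_\infty$. ∎

## 4. Proof of Theorem 2

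### Step 1. A window that fixes the index

Put $\eta=N^{-3}$. For a symmetric matrix $X$ with eigenvalues $\lambda_1\le\dots\le\lambda_n$, define
$$\sigma(X)=\begin{cases}\lambda_k+\eta&k\ge1,\\ \lambda_1-2\eta&k=0,\ s=-2,\\ s&k=0,\ s<-2.\end{cases}$$
Let $\mathcal A$ be the set of $X$ such that every $t\in[\sigma(X),\sigma(X)+\eta]$ satisfies:

* $|t-s|\le\epsilon_N$;
* $X-t$ has index $k$ and no eigenvalue in $(-\eta,\eta)$;
* $|\det(X-t)|\ge e^{N(\Phi(s)-\epsilon_N)}$.

If $\epsilon_N\to0$ slowly enough, a GOE matrix lies in $\mathcal A$ with probability tending to 1. Indeed, $\sigma(X)\to s$ in probability, by the semicircle law and the convergence of the extreme eigenvalues. By [APSSS, Theorem 2], an interval of length $l$ contains at least $j$ eigenvalues with probability at most $(CNl)^j/j!$. Union bounds over $[-3,3]$ show that, with high probability, all gaps exceed $3\eta$ and every interval of length $N^{-1/2}$ contains at most $C\sqrt N$ eigenvalues.

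The gap bound gives the second property. The eigenvalues within a small distance $\delta$ of $t$ then contribute at least $-C\sqrt N\log N-CN\delta\log(1/\delta)$ to $\log|\det(X-t)|$. The semicircle law handles the other eigenvalues, which gives the third property.

### Step 2. The weighted count

On $V$ use the coordinate $s$ and, in the non-pure case, also $u^\perp=u-s\Gamma_{12}/\Gamma_{22}$. These coordinates of $z_x$ are independent. Let $\phi$ be the density of $z_x$ in these coordinates.

Let $\mathrm{Box}(X)$ be the set of $z'\in V$ with $s'\in[\sigma(X),\sigma(X)+\eta]$ and, in the non-pure case, $u'^\perp\in[u^\perp,u^\perp+\eta]$. Define
$$f_x=\frac{\mathbf 1\{X_x\in\mathcal A,\ z_x\in\mathrm{Box}(X_x)\}}{\eta^{\dim V}\phi(z_x)},\qquad m_x=\frac{f_x\mathbf 1\{K\le N\}}{\Omega_ND_x},\qquad L_N=\sum_xm_x .$$
Then $\mathbb E^x[f_x\mid X_x]=\mathbf 1_{\mathcal A}(X_x)$ and $f_x\le e^{N\|z\|^2/2+o(N)}$. By (2) and (4), $\mathbb EL_N\to1$.

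A point with $m_x>0$ has index $k$ and satisfies $z_x=z+o(1)$. Moreover,
$$m_x\le e^{-N\Sigma(z)+o(N)}.\tag{12}$$
So it suffices to prove that $\mathbb P(L_N\ge e^{-\delta N})\to1$ for every $\delta>0$.

### Step 3. The second moment

Write $\vartheta=\vartheta(z)$, and recall that $|\vartheta|<1+b$. We claim that
$$\limsup\mathbb EL_N^2\le\Xi:=\frac1{(1-b)\sqrt{(1+b)^2-\vartheta^2}} .\tag{13}$$
Fix a small $\epsilon>0$ and split $\sum_{x,y}m_xm_y$ according to the overlap. The diagonal has expectation $o(1)$, by (12) and $\Sigma(z)>0$.

**Overlaps in $[\epsilon,1)$.** By (5) and the definition of $\mathcal A$, distinct points of positive mass satisfy $1-r\ge N^{-9}$. By (G4) and Lemma 5, uniformly in $r$,
$$\mathbb E_r[f_xf_y]\le e^{N\|z\|^2+o(N)}\,\mathbb P_r\big(z_x+z_y=2z+o(1)\big)\le e^{NQ_r(z)+o(N)}.$$
By (3) and (9), these pairs contribute at most $\exp(-N\Lambda(z)\inf_{[\epsilon,1)}\ell+o(N))$. This tends to 0.

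**Overlaps in $(-\epsilon,\epsilon)$.** Let $\phi_r$ be the density of $(z_x,z_y)$ under $\mathbb P_r$. By (G4) and (G5), for $z',z''=z+o(1)$,
$$\frac{\phi_r(z',z'')}{\phi(z')\phi(z'')}\le\exp\big(NQ_r(z)+o(N)r^2\big).\tag{14}$$

The boxes depend on $(z_x,z_y)$ through the corner entries $a_x,a_y$, and we must control this dependence. By regression, $(a_x,a_y)$ is a linear function of $(z_x,z_y)$ plus an independent residual. At $r=0$, (G5) shows that the coefficient of $s_x$ in $a_x$ is 0, and that the coefficient of $s_y$ is $2b/(1+d)<1$. So for small $\epsilon$, the linear map $(s_x,s_y)\mapsto(a_x,a_y)$ has $\ell^\infty$ operator norm at most some $\lambda_*<1$.

Condition on the residuals, the rows and the minors, and fix the two $u^\perp$ coordinates. As a function of the corner entry, each eigenvalue $\lambda$ of $X_x$ is increasing, with derivative $(1+w_x^T(\hat X_x-\lambda)^{-2}w_x)^{-1}$. Let $\chi\le1$ be the supremum of this expression over $|\lambda-s|\le\epsilon_N+2\eta$ and over the two points. If $s<-2$, then $\sigma$ is constant and we put $\chi=0$.

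Take two values of $(s_x,s_y)$ for which $f_xf_y>0$, at $\ell^\infty$ distance $\Delta$. By monotonicity, the eigenvalue defining $\sigma$ stays within $\epsilon_N+2\eta$ of $s$ between the two corner values. Therefore
$$\Delta\le\eta+\chi\lambda_*\Delta .$$
So the set of such $(s_x,s_y)$ has area at most $\eta^2(1-\lambda_*\chi)^{-2}$.

Next, $\chi\to0$ in probability, uniformly in $|r|\le\epsilon$. To see this for $s\in[-2,2]$, fix a small $\delta'>0$. Let $\Pi$ be the spectral projection of $\hat X_x$ on $[s-\delta',s+\delta']$. By (G1)–(G3), with high probability, for all the relevant $\lambda$,
$$w_x^T(\hat X_x-\lambda)^{-2}w_x\ge\frac{|\Pi w_x|^2}{4\delta'^2}\ge c\,\delta'^{-1/2}.$$
Here we used $\mu_{sc}([s-\delta',s+\delta'])\ge c\delta'^{3/2}$.

Integrating (14) now gives
$$\mathbb E_r[f_xf_y]\le(1+o(1))\exp\big(NQ_r(z)+o(N)r^2\big).$$
Insert this in (3) and put $r=\tau/\sqrt N$. By (10), dominated convergence applies when $\epsilon$ is small. The limiting contribution is at most
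$$\int_{\mathbb R}\frac{d\tau}{\sqrt{2\pi(1-b^2)}}\exp\Big(-\frac{1-b^2}2\Big(1-\frac{\vartheta^2}{(1+b)^2}\Big)\tau^2\Big)=\Xi .$$

**Overlaps in $[-1,-\epsilon]$.** As in [BS], we discard negative overlaps by a geometric argument. Since $|\sum_xm_xx|^2\ge0$,
$$\epsilon\sum_{x\cdot y\le-\epsilon}m_xm_y\le\sum_{x,y}m_xm_y\,(x\cdot y)_+ .\tag{15}$$
By the preceding estimates, the right side has expectation $o(1)$. This proves (13).

### Step 4. The 2-spin spectrum explains the variance

Write $h_2(x)=\sqrt{N/2}\;x^TAx$, where $A$ is an $N\times N$ GOE matrix. For a symmetric matrix $A$, define $t_j(A)$ by the formal power series
$$\log\det(1+\zeta^2-\zeta A)=-\sum_{j\ge1}t_j(A)\zeta^j/j .$$
Thus $t_j(A)$ is twice the trace of the $j$-th Chebyshev polynomial of $A/2$. By Johansson's theorem [Jo], the variables $Y_j=(t_j(A)-\mathbb Et_j(A))/\sqrt{2j}$ converge jointly to independent standard Gaussians.

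We compute their limit under the measure $L_N\,d\mathbb P$. By (2) and (4), we may use the measure $f_x\,d\mathbb P^x$ instead. In a basis starting with $x$, write
$$A=\begin{pmatrix}A_{11}&w^T\\ w&\hat A\end{pmatrix}.$$
Under $\mathbb P^x$, Gaussian regression gives
$$A_{11}=\vartheta(z_x)+\xi,\qquad \operatorname{Var}\xi\le2/N,\qquad w\sim\mathcal N\big(0,\tfrac{1-b}N\mathrm{Id}\big).\tag{16}$$
Here $\xi$ is centered Gaussian, and $z_x$, $\xi$, $w$ and the pair $(X_x,\hat A)$ are independent.

Integrating $f_x$ over $z_x$ gives $\mathbf 1_{\mathcal A}(X_x)$. So weighting by $f_x$ changes the law of $(\xi,w,\hat A)$ by $o(1)$ in total variation, while it forces $z_x\to z$. By the Schur complement formula, coefficientwise in probability under the weighted law,
$$\frac{\det(1+\zeta^2-\zeta A)}{\det(1+\zeta^2-\zeta\hat A)}=1+\zeta^2-\zeta A_{11}-\zeta^2w^T(1+\zeta^2-\zeta\hat A)^{-1}w\ \longrightarrow\ 1-\vartheta\zeta+b\zeta^2 .$$
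We used $\int(1+\zeta^2-\zeta t)^{-1}d\mu_{sc}(t)=1$. Under $\mathbb P$, the same ratio tends to 1.

Factor $1-\vartheta\zeta+b\zeta^2=(1-\alpha_1\zeta)(1-\alpha_2\zeta)$. Since $b<1$ and $|\vartheta|<1+b$, we have $|\alpha_1|,|\alpha_2|<1$. The difference $t_j(A)-t_j(\hat A)$ tends to $\alpha_1^j+\alpha_2^j$ under the weighted law, and to 0 under $\mathbb P$. Hence under $L_N\,d\mathbb P$ the $Y_j$ converge to independent $\mathcal N(\mu_j,1)$ variables, where $\mu_j=(\alpha_1^j+\alpha_2^j)/\sqrt{2j}$. Summing the logarithmic series,
$$\exp\sum_j\mu_j^2=\big[(1-\alpha_1^2)(1-\alpha_2^2)(1-\alpha_1\alpha_2)^2\big]^{-1/2}=\Xi .$$

Let $(L,Y)$ be any subsequential limit in law of $(L_N,(Y_j)_{j\geq1})$. By (13), the $L_N$ are uniformly integrable and $\mathbb EL^2\le\Xi$. The preceding computation identifies
$$\mathbb E[L\mid Y]=\exp\sum_j\big(\mu_jY_j-\mu_j^2/2\big).$$
This variable already has second moment $\Xi$. Therefore $L=\mathbb E[L\mid Y]>0$ almost surely. It follows that $\mathbb P(L_N\ge e^{-\delta N})\to1$. ∎

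## 5. Proof of Theorem 3

We decouple the two minors in (G2) by hypercontractivity. The rows do not decouple: for $p=3$ they coincide at $r=0$. The following lemma shows that a single row has negligible influence.

**Lemma 7.** Let $W$ be an $n\times n$ GOE matrix with entry variances $1+\delta_{ij}$ and first row $(W_{11},w)$. Put
$$M_n(t)=\mathbb E|\det(W-t)|,\qquad \xi=\big(W_{11},\,(|w|^2-n+1)/\sqrt n\big).$$
By rotation invariance,
$$F_q(\xi)=\mathbb E\big[|\det(W-t)|^q\mid W_{11},w\big]^{1/q}\big/M_n(t)$$
depends on the row only through $\xi$. Uniformly in $t\in\mathbb R$,
$$F_1\le C(1+|\xi|),\qquad F_2\le Cn^{3/2}(1+|\xi|),$$
and $F_1\to1$ locally uniformly in $\xi$ as $n\to\infty$.

*Proof.* We first show that
$$\mathbb E\det(W-t)^2\le4n^3M_n(t)^2.\tag{17}$$
Let $\mathrm{He}_j$ be the monic Hermite polynomials for the standard Gaussian measure. By [K, Lemma 2.3], the left side of (17) has exponential generating function $e^{t^2\zeta/(1+\zeta)}(1-\zeta)^{-5/2}(1+\zeta)^{-1/2}$. Mehler's formula then gives
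$$\mathbb E\det(W-t)^2=n!\sum_{j\le n}(n-j+1)\,\mathrm{He}_j(t)^2/j! .$$
The expected characteristic polynomial in dimension $j$ is $\mathrm{He}_j$, so $|\mathrm{He}_j|\le M_j$. Integrating over one diagonal entry gives $M_j\ge\mathbb E|W_{11}|\,M_{j-1}\ge M_{j-1}$. By the Christoffel–Darboux formula,
$$\sum_{j<n}\frac{\mathrm{He}_j^2}{j!}=\frac{n\,\mathrm{He}_{n-1}^2-(n-1)\mathrm{He}_n\mathrm{He}_{n-2}}{(n-1)!}\le\frac{(2n-1)M_n^2}{(n-1)!}.$$
These facts give (17).

Rotate $w$ onto a coordinate axis and expand the determinant. It takes the form $P_0+\xi_1P_1+\xi_2P_2$, where $(P_0,P_1,P_2)$ is independent of $\xi$. The variables $\xi_1,\xi_2$ are independent and centered, with $\mathbb E|\xi_i|\ge c$. Conditional Jensen therefore gives $\|P_i\|_q\le C\|\det(W-t)\|_q$ for $q=1,2$. This proves both bounds, and shows that $F_1$ is $C$-Lipschitz.

Now tilt the law of $W$ by $|\det(W-t)|/M_n(t)$. By (17) and Jensen's inequality, the tilted law has relative entropy at most $\log(4n^3)$. The original law is a product measure, and each independent entry lies in at most two rows. By Shearer's inequality for relative entropy, the relative entropies of the $n$ row marginals sum to at most $2\log(4n^3)$. They are all equal by symmetry.

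The first row marginal has density $F_1$, so Pinsker's inequality gives $\mathbb E|F_1(\xi)-1|\le C\sqrt{\log n/n}$. Since $F_1$ is uniformly Lipschitz and $\xi$ converges in law to a nondegenerate Gaussian vector, $F_1\to1$ locally uniformly. ∎

### Proof of part (a)

Let $s_*$ be the point of $\overline U$ closest to 0. It is the unique maximizer of $\bar\Sigma$ on $\overline U$, and $\bar\Sigma(s_*)>0$.

**An exponential bound.** Fix $s\in\mathbb R$ and $\epsilon\ge0$. The expected number of pairs $x\ne y$ with $s_x,s_y\in[s-\delta,s+\delta]$ and overlap at least $\epsilon$ is at most
$$\exp\Big(N\Big[2\bar\Sigma(s)+\sup_{\epsilon\le r<1}\big(-S(s)\ell(r)\big)+o_\delta(1)\Big]+o(N)\Big).\tag{18}$$
For $1-r\ge e^{-N^2}$, this follows from (3), (9), (G4), (11), and Hölder's inequality with (6) for large $q$. The factor $(1-r)^{-1}$ costs only $N^2$ on integration. For the remaining overlaps, (5) gives
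$$D_xD_y\le(1-r)(CK)^{2n},\tag{19}$$
so by (4) their contribution is at most $e^{CN-N^2}$.

**Localization.** Among any $N+2$ vectors in $\mathbb R^N$, two have nonnegative inner product. By Turán's theorem, any $m$ points therefore form at least $m^2/(N+1)$ ordered pairs of nonnegative overlap, counting the diagonal.

We have $0\le\ell\le1$ and $\bar\Sigma\le S$. So (7) and (18) show that the count in a small window around $s$ has second-moment exponent at most $\max(2\bar\Sigma(s),\bar\Sigma(s))+o_\delta(1)$. By (4), (7) and (19), the count with $|s_x|>C'$ has second moment $o(1)$ when $C'$ is large.

By compactness, for each $\delta>0$ the points with $s_x\in U$ and $|s_x-s_*|\ge\delta$ contribute $o(\mathbb EZ)$ in $L^2$. We may therefore replace $U$ by $U\cap(s_*-\delta,s_*+\delta)$.

Fix a small $\epsilon>0$, and then take $\delta$ small. By (18) and $S(s_*)>0$, the pairs with overlap in $[\epsilon,1)$ contribute $o((\mathbb EZ)^2)$ to $\mathbb EZ^2$. So does the diagonal.

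**Small overlaps.** Since $\beta_2=0$, (G5) bounds the $\mathbb P_r$-density of $(s_x,s_y)$ on $U^2$ by $e^{CN|r|^3}$ times the product of the one-point densities. So the contribution of $|r|<\epsilon$ to $\mathbb EZ^2/(\mathbb EZ)^2$ is at most
$$\int_{-\epsilon}^\epsilon\pi_N(r)e^{CN|r|^3}R_N(r)\,dr,\qquad R_N(r)=\sup_{s',s''\in U}\frac{\mathbb E_r[D_xD_y\mid s_x=s',s_y=s'']}{\mathbb E|\det(X-s')|\;\mathbb E|\det(X-s'')|},\tag{20}$$
where $X$ is an $n\times n$ GOE matrix.

Condition also on both first rows. Nelson's hypercontractive inequality says that, for $\rho$-correlated standard Gaussian vectors $G,G'$,
$$\mathbb E[\psi(G)\psi'(G')]\le\|\psi\|_{1+|\rho|}\|\psi'\|_{1+|\rho|}.$$
Apply it to the minors, using (G1) and (G2), and interpolate between $L^1$ and $L^2$. With $\iota=2|\rho|/(1+|\rho|)=O(|r|)$, we obtain
$$R_N(r)\le\sup_{s',s''}\mathbb E_r\Big[\prod_{i\in\{x,y\}}F_1(\xi_i)^{1-\iota}F_2(\xi_i)^{\iota}\ \Big|\ s_x=s',s_y=s''\Big].$$
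Here $\xi_i$ and $F_q$ are those of Lemma 7 for the matrix $\sqrt NX_i$ and $t=\sqrt Ns_i$.

Put $r=\tau/\sqrt N$. By (G4) and (G5) with $b=0$, the variable $\sqrt Na_i$ has conditional mean $O(|\tau|)$ and conditional variance at most 2. By (G3), the entries of $\sqrt Nw_i$ have variance $1-O(r^2)$. Thus the conditional $L^4$ norm of $\xi_i$ is at most $C(1+|\tau|)$.

Lemma 7 now gives $\limsup_N R_N(\tau/\sqrt N)\le1$ for each fixed $\tau$, since $n^{\iota}\to1$. It also gives the uniform bound
$$R_N\le Cn^{3\iota}(1+\tau^2)\le Ce^{C|\tau|}(1+\tau^2).$$
Moreover, $N^{-1/2}\pi_N(r)e^{CN|r|^3}$ converges to the standard Gaussian density in $\tau$. For small $\epsilon$ it is at most $Ce^{-\tau^2/4}$.

By dominated convergence, (20) has limit superior at most 1. With an extra factor $r_+$ it tends to 0. Inequality (15) with unit masses then handles the overlaps below $-\epsilon$. Hence $\mathbb EZ^2/(\mathbb EZ)^2\to1$. ∎

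### Proof of part (b)

Let $Z=\mathrm{Crt}_N(\mathbb R)$ and $\tilde Z=Z/\mathbb EZ$. For $j=1,2$, let $\mathcal L_j$ be the likelihood ratio that changes the variance of the $N^2$ couplings $J_{i_1i_2}$ to $(1+j/N)^{-1}$. Then
$$\mathcal L_1^2=\Big(\frac{(1+1/N)^2}{1+2/N}\Big)^{N^2/2}\mathcal L_2\le2\mathcal L_2 .$$

By (2), $\mathbb EZ=\Omega_N\mathbb E|\det(X-s)|$, where $s\sim\mathcal N(0,(1+1/d)/N)$ is independent of $X$. This depends on the mixture only through $d$, and does not need the normalization $\nu(1)=1$.

The change of variance replaces $d$ by $d+jb(d-1)/N+O(N^{-2})$. This multiplies $\Omega_N$ by $e^{jb(d-1)/(2d)}+o(1)$. It multiplies the density of $s$ by $(1+o(1))e^{-c_Ns^2}$, with $0\le c_N\le C$. By (7), $s\to0$ in probability under the determinant-weighted law. Therefore
$$\mathbb E[\tilde Z\mathcal L_j]\to e^{jb(d-1)/(2d)}>1 .$$

Suppose $\tilde Z\to1$ in probability. Since $\tilde Z\ge0$ and $\mathbb E\tilde Z=1$, the convergence holds in $L^1$. Cauchy–Schwarz then gives
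$$\big|\mathbb E[(\tilde Z-1)\mathcal L_1]\big|^2\le\mathbb E|\tilde Z-1|\cdot2\,\mathbb E[(\tilde Z+1)\mathcal L_2]\to0 .$$
This contradicts the previous display for $j=1$. ∎

## 6. Proof of Theorem 4

### Proof of part (a)

We show that almost all of the mean comes from disorder in which $A$ has an atypical spectrum. For $\lambda>2$ put $\varphi(t)=1/\max(\lambda-t,\lambda-2)$. Since $\int(2-t)^{-1}d\mu_{sc}(t)=1$, we can choose $\lambda>2$ and $\delta'>0$ with
$$1+b+\delta+(1-b)\Big(\int\varphi\,d\mu_{sc}-2\delta'\Big)>\lambda .\tag{21}$$
Let $\mathcal G$ be the event that $\|A\|<\lambda$ and that $\frac1N\operatorname{tr}\varphi(\pm A)\ge\int\varphi\,d\mu_{sc}-\delta'$ for both signs. Gaussian concentration gives $\mathbb P(\mathcal G^c)\le e^{-cN}$.

Use the block decomposition of Step 4. On $\mathcal G$, interlacing and positivity of the Schur complement of $\lambda-A$ give
$$\tfrac1N\operatorname{tr}\varphi(\hat A)\ge\int\varphi\,d\mu_{sc}-2\delta',\qquad A_{11}+w^T\varphi(\hat A)w<\lambda .$$
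Under $\mathbb P^x$, condition on $(z_x,X_x,\hat A)$ with $\vartheta(z_x)\ge1+b+\delta$. If the first inequality holds, then (16), (21) and Bernstein's inequality show that the second has conditional probability at most $e^{-c'N}$. Negative $\vartheta$ is symmetric. By (2),
$$\mathbb E\big[\mathrm{Crt}_{N,k}\{z_x\in F\}\mathbf 1_{\mathcal G}\big]\le e^{-c'N}\,\mathbb E\,\mathrm{Crt}_{N,k}\{z_x\in F\}.$$
Markov's inequality finishes the proof. ∎

### Proof of part (b)

Here $d=2$, $b=1/2$ and $E_\infty=11/(4\sqrt3)$. Write $z=-(\alpha\beta_2v_2/\sqrt2+\omega\beta_4v_4)$. Then
$$u=-\frac{\alpha+\omega}{\sqrt3},\qquad s=-\frac\alpha2-\omega,\qquad\vartheta=-\alpha,\qquad\|z\|^2=\frac{\alpha^2}2+\omega^2 .$$
Put $t=r^2$, so that $T=1+t(3+t)/4$. In the basis $(\beta_2v_2,\beta_4v_4)$, the matrix $\Gamma$ is the identity and
$$\Gamma_r^+=\frac1{3+4t}\begin{pmatrix}3+5t+4t^2&-2\sqrt2t^2\\-2\sqrt2t^2&3+4t+3t^2\end{pmatrix}.$$
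With $P(t)=3+5t+7t^2+t^3$, this gives
$$2Q_r=\frac t{P(t)}\big[\alpha^2(1+4t+t^2)+2\omega^2t(3+t)-8\alpha\omega t\big].$$

**Energies above $-E_\infty$.** Parametrize the line $s=-2$ by $\alpha=\frac43-2v$ and $\omega=\frac43+v$. The ridge point is $v=0$, and $u=-E_\infty$ corresponds to $v=-\frac1{12}$. On this line,
$$\Sigma=\tfrac12\log2-\tfrac13-\tfrac32v^2,$$
$$2Q_r=2Q_r|_{v=0}+\frac t{P(t)}\Big[-\tfrac{16}3(1-t)v+(4+38t+6t^2)v^2\Big].\tag{22}$$
In particular $\theta_k(-E_\infty)=\frac12(\log2-\frac{11}{16})>0$, and $\Lambda$ is concave in $v$.

First let $0\le v\le\frac13$. We have
$$4+38t+6t^2-3P(t)=(1-t)(3t^2+18t-5)\le16(1-t).$$
So the last term of (22) is at most $3v^2t$. Since $\log T$ is concave in $t$, we have $t\le\ell$. Lemma 6 now gives $\Lambda\ge\Sigma$ on this range, which contains the positive zero of $\Sigma$.

At $v=-\frac1{12}$ we have $2Q_r=t(18+27t+43t^2)/(8P(t))$. The elementary inequality $\log(1+x)\ge3x(2+x)/(6+6x+x^2)$ for $x\ge0$ gives
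$$\log T\ge\frac{t(72+51t+18t^2+3t^3)}{96+72t+33t^2+6t^3+t^4}.$$
Subtract $2Q_r$ from the right side. Over the product of the denominators, the numerator is
$$t^2\,(216-162t+129t^2-63t^3+27t^4-19t^5),$$
which is nonnegative on $[0,1]$. So $\Lambda\ge0$ at $v=-\frac1{12}$. By concavity, $\Lambda>0$ on $(-\frac1{12},0]$. This proves $(-E_\infty,-E_\infty^-)\subset J_k$.

**Energies below $-E_\infty$.** Fix $u<-E_\infty$. The maximum of $\Sigma-kI$ over $\{(u',s):u'\le u,\ s\le-2\}$ is $\theta_k(u)$. Every maximizer has $\alpha>\frac32=1+b$:

* If $s=-2$, then $\alpha=2(\sqrt3|u'|-2)>\frac32$.
* If $s<-2$, stationarity in $s$ reads $2\alpha-\frac32|s|=(k+1)I'(|s|)$, so again $\alpha>\frac32$.

The function $\Sigma-kI$ is continuous and tends to $-\infty$ at infinity. So for small $\delta$, its supremum over the part of this set with $|\vartheta|\le1+b+\delta$ is strictly below $\theta_k(u)$. Apply the fixed-index form of (8) and Markov's inequality to that part. Apply part (a) and the same first-moment bound to the rest. ∎
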